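\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}

\title{Computability and the recognition of standard symplectic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$. We show that no algorithm recognizes the standard $\C^n$ among finite type Stein manifolds diffeomorphic to $\R^{2n}$, and that no algorithm recognizes the standard contact structure among Stein fillable contact structures on $S^{2n-1}$. This range of dimensions is optimal. The symplectic statement remains true when $\C^n$ is replaced by any finite type Stein manifold of dimension $n$. The proofs use flat surface bundles to turn the membership problem for a product of free groups into the question of whether a Legendrian sphere is loose.
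\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Up to deformation, a Stein domain is the same thing as a Weinstein domain: a compact exact symplectic manifold $W$ built by attaching handles along isotropic spheres \cite{CE}. Its boundary is a contact manifold, and its completion $\widehat W$ is a finite type Stein manifold. We call a Weinstein domain \emph{explicit} if we are given its handles together with a procedure computing the attaching maps to any required accuracy. A good enough approximation determines the domain up to deformation, so we can ask what an algorithm is able to decide about it.

Seidel \cite[Section 6]{Se} proved that the isomorphism problems for simply connected Liouville domains and contact manifolds are unsolvable. He did so even for contact structures on one fixed manifold, and he asked whether that manifold could be a sphere. McLean \cite{Mc} showed that it can when $n\geq 8$. To each presentation $P$ of a group $G_P$ he associated a Stein manifold diffeomorphic to $\R^{2n}$ and a contact structure on $S^{2n-1}$, which agree with those of the empty presentation exactly when $G_P$ is trivial. None of his examples is standard. His theorems therefore leave open the lower dimensions, and in every dimension they leave open whether the standard structures can be recognized. We know of no later progress on these two questions, and we answer both. All presentations below are finite, and $P\mapsto X_P$, like the other constructions, is an algorithm.

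\begin{theorem}\label{thm:symp}
Let $n\geq 3$. To each group presentation $P$ one can associate an explicit Weinstein domain $X_P$, diffeomorphic to the $2n$ dimensional ball, such that $\widehat X_P$ is symplectomorphic to the standard $\C^n$ if and only if $G_P$ is trivial. Hence no algorithm recognizes $\C^n$.
\end{theorem}

\begin{theorem}\label{thm:cont}
Let $n\geq 3$. The contact structure on $\partial X_P\cong S^{2n-1}$ is homotopic to the standard one as an almost contact structure. It is contactomorphic to the standard one if and only if $G_P$ is trivial.
\end{theorem}

The bound $n\geq 3$ cannot be lowered. By theorems of Gromov and Eliashberg, $S^3$ has only one fillable contact structure, and its Weinstein filling is unique up to deformation \cite[Chapter 16]{CE}.

McLean also treated the diffeomorphism types of affine varieties with trivial first Chern class and subcritical handles attached, again with $n\geq 8$ and with an exotic structure as the model to be recognized. On the symplectic side we can remove all of these restrictions.

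\begin{theorem}\label{thm:sympgen}
Let $W$ be any connected Weinstein domain of dimension $2n\geq 6$. To each $P$ one can associate an explicit Weinstein domain $W_P$, obtained by attaching a smoothly trivial Weinstein cobordism to $W$, such that $\widehat W_P$ is symplectomorphic to $\widehat W$ if and only if $G_P$ is trivial.
\end{theorem}

\begin{theorem}\label{thm:contgen}
Let $(Y,\xi)$ be the boundary of a flexible Weinstein domain of dimension $2n\geq 6$ with trivial first Chern class. To each $P$ one can associate an explicit Stein fillable contact structure $\xi_P$ on $Y$, homotopic to $\xi$ as an almost contact structure, which is contactomorphic to $\xi$ if and only if $G_P$ is trivial.
\end{theorem}

Every Weinstein domain of dimension at least $6$ has a flexible structure in the same almost symplectic class. So Theorem \ref{thm:contgen} covers all the almost contact manifolds considered in \cite{Mc}. We do not know whether it holds for every Stein fillable $\xi$. The construction also gives the following.

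\begin{theorem}\label{thm:leg}
For $n\geq 3$, no algorithm decides whether a Legendrian sphere in the standard contact $S^{2n-1}$ is loose.
\end{theorem}

Here is the idea of the proof. The constructions in \cite{Se,Mc} realize a group as the fundamental group of a closed manifold and then take a cotangent bundle. This is not available when $n=3$, so we use monodromy instead. The product $\Gamma$ of two free groups acts on a surface $S$, and it acts freely on the orbit of a closed curve $c$. Choose a subgroup $H\subset\Gamma$ with unsolvable membership problem, and form an $S$-bundle with monodromy group $H$ over a cotangent bundle. We modify this bundle in two places. The first modification obstructs the curve $c$ but lets every other curve $g(c)$ pass. The second is a handle attached along a Legendrian sphere $\Lambda_w$ which lies along the curve $w(c)$. If $w\in H$, then parallel transport carries $\Lambda_w$ to the obstruction, where it becomes loose. If $w\notin H$, then all the curves $hw(c)$ with $h\in H$ pass the obstruction, and their sum gives a module over the wrapped Fukaya category which is non-zero on the cocore of the handle. Finally we merge all critical handles into one and kill the topology.

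Several ingredients come from earlier work. The subgroup $H$ is Mihailova's \cite{Mi}. Membership problems of this kind were placed in mapping class groups by Stillwell \cite{St} and in symplectic mapping class groups by Keating \cite{Ke}. Reducing to a single critical handle, and producing loose charts from handle slides, are ideas of Lazarev \cite{L1,L2}. Deleting cocores in order to localize a Fukaya category is used by Lazarev and Sylvan \cite{LS}. Our categorical tools are those of Ganatra, Pardon and Shende. Related undecidability results for abstract dg algebras are in \cite{MR}.

Section \ref{sec:main} contains the construction, states four propositions about it, and deduces the theorems. The propositions are proved in Sections \ref{sec:loose}--\ref{sec:plumb}. One local computation is left to the appendix.

\section{The main argument}\label{sec:main}

\subsection{Loose Legendrians and handle attaching}

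Throughout, $n\geq 3$. A handle of a $2n$ dimensional Weinstein domain is \emph{critical} if it has index $n$, and \emph{cocore} always means the Lagrangian cocore of a critical handle. If $C$ is a cocore of $W$, then $W\setminus C$ denotes the domain with that handle deleted. A Weinstein domain or cobordism is \emph{flexible} if its critical handles are attached along loose Legendrians \cite{Mu,CE}. We use two facts.

\begin{enumerate}
\item[(F1)] Suppose an open set is contactomorphic to $J^1(I\times O)$, where $I$ is an interval and $O\subset\R^{n-2}$ is open, and that in this set a Legendrian has front $(\text{zigzag})\times O$. Then a compact part of this set contains a loose chart \cite{Mu}, \cite[Section 2]{CM}.
\item[(F2)] A flexible Weinstein structure can be deformed so that its Morse function is any given one with no critical points of index above $n$ \cite[Chapter 14]{CE}. In particular a flexible ball is standard and a flexible product cobordism is trivial.
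\end{enumerate}

\begin{lemma}\label{lem:keep}
Let $\Lambda\subset Y$ be a loose Legendrian sphere. Let $\Sigma\subset Y\setminus\Lambda$ be an isotropic link which is either subcritical or loose in $Y\setminus\Lambda$. Then $\Lambda$ is loose in $Y\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $O$ be a loose chart for $\Lambda$. A smooth isotopy preserving $\Lambda$ shrinks $O$ into a small neighbourhood of a point of $\Lambda$. So $\Sigma$ is smoothly isotopic in $Y\setminus\Lambda$ to a link missing $O$. By the h-principles of Gromov and Murphy \cite[Chapter 7]{CE}, the new link and the isotopy can be made isotropic. The inverse of the resulting contact isotopy fixes $\Lambda$ and moves $O$ off $\Sigma$.
\end{proof}

Let $L\subset\partial V$ be a link of $\ell$ oriented Legendrian spheres, and let $Z$ be $S^n$ with $\ell$ discs removed. Gluing $T^*Z$ to $V$ along $L=\partial Z$ is called \emph{merging} $L$. A handle decomposition of $Z$ shows that this amounts to attaching $\ell-1$ handles of index one, and then one critical handle along the connected sum of the components of $L$. The feet of the $1$-handles can be put anywhere on $L$. So if one component of $L$ is loose in the complement of the others, then the connected sum is loose.

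\subsection{Wrapped Fukaya categories and their properties}

Let $\K=\Z/2$. We write $\W(X,\Lambda)$ for the wrapped Fukaya category over $\K$ of a Weinstein sector $X$ stopped at a Legendrian $\Lambda$. In Sections \ref{sec:modules} and \ref{sec:merge} it is $\Z$-graded. Modules need not have finite rank. An object is non-zero exactly when some module is non-zero on it. The following properties are known.

\begin{enumerate}
\item[(W1)] $\W$ is invariant under deformation and covariant for inclusions of sectors, so modules restrict to subsectors. It is generated by cocores and linking discs. There is a fully faithful K\"unneth functor $\W(X)\otimes\W(X')\to\W(X\times X')$, compatible with inclusions \cite{GPS1,GPS2}.
\item[(W2)] (Stop removal \cite{GPS2}.) $\W(X)$ is the quotient of $\W(X,\Lambda)$ by the linking discs of $\Lambda$.
\item[(W3)] (Pushout formula \cite{GPS2}.) Suppose a hypersurface disjoint from the stop cuts $X$ into Weinstein sectors $X_1,X_2$ whose common symplectic boundary $F$ is Weinstein. Then, after passing to twisted complexes, the category of $X$ is the homotopy pushout of those of $X_1$ and $X_2$ over $\W(F)$. So a module on $X$ is a pair of modules on $X_1,X_2$ with an isomorphism between their restrictions to $F$.
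\item[(W4)] (\cite[Theorem 1.1 and Proposition 1.3]{GPS3}.) Modules over $\W(T^*M,\Lambda)$ are complexes of sheaves on $M$ whose microsupport at infinity lies in $\Lambda$. Their values on cotangent fibers and linking discs are the stalks and microstalks. This is compatible with restriction to open sets and with enlarging $\Lambda$. (The stop should be subanalytic. For smooth $\Lambda$ this holds after a small isotopy, which changes neither side.)
\item[(W5)] The ungraded symplectic cohomology ring $SH^*(X)$ of a Weinstein domain depends only on the symplectomorphism type of $\widehat X$ \cite{Se}. It is isomorphic to the Hochschild cohomology of $\W(X)$ \cite{Ga,CDGG}, so it vanishes exactly when all cocores are zero. It vanishes if $X$ is flexible \cite{MS}.
\item[(W6)] If $X$ is flexible and $c_1(X)=0$, then $SH^*(X')=0$ for every Weinstein filling $X'$ of $\partial X$ \cite[Corollary 1.3]{Zh}. For the standard sphere this is due to Seidel and Smith \cite[Corollary 6.5]{Se}.
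\end{enumerate}

By (W2) and (W3), attaching a subcritical handle does not change $\W$, and $\W(X\setminus C)$ is the quotient of $\W(X)$ by $C$. Also, a rank one local system on $S^{n-1}$ is constant. So if $\Lambda$ is a sphere, a module over $\W(X,\Lambda)$ extends over the handle attached along $\Lambda$ whenever its restriction to $T^*\Lambda$ is a direct sum of rank one modules.

\subsection{Construction of our Weinstein domains}\label{sec:construction}

Let $\Gamma=F_2\times F_2$ be the product of two free groups of rank two.

\begin{lemma}\label{lem:mih}
There are a subgroup $H=\langle g_1,\dots,g_r\rangle$ of $\Gamma$ and an algorithm $P\mapsto w_P\in\Gamma$ such that $w_P\in H$ if and only if $G_P$ is trivial.
\end{lemma}

\begin{proof}
Presentations of the trivial group form a recursively enumerable set. By the Novikov--Boone theorem \cite[Chapter 12]{Ro}, there are a finitely presented two generator group $G_0$ and computable words $v_P$ such that $v_P=1$ in $G_0$ exactly when $G_P$ is trivial. Following \cite{Mi}, let $H$ consist of the pairs with equal images in $G_0$. It is generated by the diagonal and by the pairs $(\varrho,1)$ with $\varrho$ a relator. Put $w_P=(v_P,1)$.
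\end{proof}

\subsubsection*{The fiber}
Let $c=\R/10\Z$ with coordinate $u$. Let $(S,\lambda_S)$ be the Weinstein surface obtained by plumbing the cotangent bundles of a chain of five exact circles
\[\beta_1,\ \alpha_1,\ c,\ \alpha_2,\ \beta_2,\]
where $\alpha_i$ meets $c$ at $u=i$. Four arcs, crossing $\alpha_1$ and $\alpha_2$ on either side of $c$, cut $S$ into Weinstein sectors $S_c$ and $S'$. Here $S_c$ corresponds to $T^*c$ stopped at the four ends of the fibers over $u=1,2$. We choose $\lambda_S$ so that the interior of $S_c$ is $T^*c$ with its standard Liouville form. Frame $S$ so that all five circles have rotation number zero. Let $K$ be the union of thin annuli around the $\alpha_i$ and $\beta_i$.

\begin{lemma}\label{lem:action}
$\Gamma$ acts on $S$ by graded symplectomorphisms supported in $K$, and $g^*\lambda_S-\lambda_S$ has a primitive supported in $K$ for each $g$. If $g\neq1$, then $g[c]$ is not a multiple of $[c]$ in $H_1(S;\Z)$.
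\end{lemma}

\begin{proof}
Let $\tau_i,\sigma_i$ be Dehn twists about $\alpha_i,\beta_i$. Let the $i$th factor of $\Gamma$ act through the generators $\tau_i^2$ and $\sigma_i^2\tau_i^2\sigma_i^{-2}$. The two factors have disjoint supports, so this is an action. The first assertion holds because the circles are exact and have rotation number zero.

One of the classes $[c]\pm[\beta_i]$ is orthogonal to $\alpha_i$ and $\beta_i$, and so is fixed by $\tau_i$ and $\sigma_i$. Hence
\[g[c]-[c]=\pm(g[\beta_1]-[\beta_1])\pm(g[\beta_2]-[\beta_2]).\]
On the span of $[\alpha_i],[\beta_i]$, the maps $\tau_i^2,\sigma_i^2$ freely generate a subgroup of $SL_2(\Z)$, in which the stabilizer of $[\beta_i]$ is generated by $\sigma_i^2$. The $i$th factor of $\Gamma$ embeds in this subgroup with zero exponent sum in $\sigma_i^2$, so it meets the stabilizer trivially.
\end{proof}

\subsubsection*{The bundle}
Let $B$ be the connected sum of $r$ copies of $S^1\times S^{n-2}$. Cutting $B$ along $r$ spheres $\Sigma_i$ gives $S^{n-1}$ with $2r$ holes. Multiply this by $\widehat S$ and reglue along $\Sigma_i$ using $g_i$. The result is a flat bundle over $B$ with monodromy group $H$. By a \emph{flat trivialization} we mean one of the given local trivializations composed with an element of $\Gamma$.

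By Lemma \ref{lem:action} and a partition of unity, the bundle carries a $1$-form $\mu$ which in every flat trivialization is $\lambda_S+df$, with $f$ vanishing outside $K$. Pull the bundle back to $T^*B$ and give it the form $\lambda_{\rm can}+\mu$. The Liouville field differs from the product one by a bounded vector field supported over $K$. So this is the completion of a Liouville domain $E$. Its tangent bundle is trivial, because $B$ is stably parallelizable and each $g_i$ preserves the framing of $S$ up to homotopy.

Fix a ball $D\subset B$ missing the $\Sigma_i$ and a point $b\in D$. Identify $D$ with the ball of radius $10$ in $\R^{n-1}$ centered at $b$, and assume that $\mu=\lambda_S$ over $D$. Let $U,U'\subset D$ be disjoint closed balls of radius $2$, with $U$ centered at $b$. Let $\Pi\subset S^*(c\times D)$ be the conormal of $\{u=1\}\cup\{u=2\}$. The inclusion $T^*c\subset\widehat S$ identifies $S^*(c\times D)\setminus\Pi$ with an open subset of $\partial E$.

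\begin{lemma}\label{lem:wein}
After a small deformation $E$ is Weinstein. Its cocores are the cotangent fiber $N$ of $c\times D$ at $(0,b)$ and the products of certain arcs in $S'$ with $T^*_bB$.
\end{lemma}

\begin{proof}
Take a Morse function $\phi$ on $B$ whose only local maximum is $b$. Choose $\mu$ to be $\lambda_S$, in some flat trivialization, near each critical point of $\phi$. Apply to $\lambda_{\rm can}$ the usual small perturbation associated with $\phi$. Near the critical points of $\phi$, also perturb $\lambda_S$ to be Morse, with a single zero of index one on $c$, located at $u=0$.

The Liouville field now projects to a positive multiple of $\nabla\phi$, and it is a product near the critical points of $\phi$. So $\phi$ plus a small multiple of a fiberwise Lyapunov function is a Lyapunov function. The zeros of index $n$ lie over $b$ and have the stated cocores. These discs are conical throughout the deformation, so Gray's theorem identifies the old and new boundaries in a way which preserves the belt spheres.
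\end{proof}

Note that $\partial N$ is the only belt sphere which meets $S^*(c\times D)\setminus\Pi$.

\subsubsection*{Three Legendrian spheres}
For $x\in U$ with $|x|\leq1$, put
\[\varphi_-(x)=3-4(1-|x|^2)^{3/2},\qquad \varphi_+(x)=3+\tfrac12(1-|x|^2)^{3/2}.\]
The graphs $u=\varphi_\pm(x)$ form a flying saucer front which encloses $(0,b)$. Let $\Lambda_+$ and $\Lambda_-$ be its two Legendrian lifts, with $p_u>0$ and $p_u<0$ respectively. They are disjoint from $\Pi$ and $\partial N$.

Next let $\Omega_0\subset[0,1]\times[-1,1]$ be a closed region in the $(\rho,t)$ half plane, symmetric in $t$, bounded by the axis $\rho=0$ and by an embedded curve from $(0,1)$ to $(0,-1)$. The curve is horizontal near the axis. It is smooth except for one cusp at $(\frac12,0)$, which points into $\Omega_0$. (So it is half of a nephroid.) Take coordinates $(x',t)\in\R^{n-2}\times\R$ centered at the center of $U'$. Let $\chi(u)\geq 0$ be a smooth convex function which vanishes exactly on $[-2,4]$ and exceeds $1$ at $u=-3$ and $u=5$. Put
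\[\Omega=\Big\{(u,x',t)\in(-3,5)\times U' : \big(\sqrt{|x'|^2+\chi(u)},\,t\big)\in\Omega_0\Big\}.\]
This is a ball with a cuspidal groove around its equator. Coorient $\partial\Omega$ outwards where $t>0$ and inwards where $t<0$. It is then the front of a Legendrian sphere $\Lambda\subset S^*(c\times U')$. Over $-2\leq u\leq4$ this front is a product, so $p_u=0$ there. In particular $\Lambda$ misses $\Pi$.

A \emph{placement} $\kappa$ is an embedding of $U'$ in $B\setminus U$ together with a flat trivialization over the image. In this trivialization $\mu=\lambda_S+df$. Subtracting $d$ of a cut-off of $f$ gives a form $\mu_\kappa$ which equals $\lambda_S$ over the image and equals $\mu$ over $U$. Then $\kappa$ carries $\Lambda$ to a Legendrian for $\lambda_{\rm can}+\mu_\kappa$. Gray's theorem, applied to the linear path from $\mu_\kappa$ to $\mu$, moves this to a Legendrian sphere $\Lambda_\kappa\subset\partial E$. The Gray isotopy is stationary over $U$. So $\Lambda_\kappa$ lies over $B\setminus U$, and a path of placements gives a Legendrian isotopy over $B\setminus U$.

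For $w\in\Gamma$, let $\kappa_w$ be the inclusion of $U'$, with the trivialization in which the model curve $c$ is sent to $w(c)$. Put $\Lambda_w=\Lambda_{\kappa_w}$, and define
\[V_w=(E\setminus N)\cup(\text{critical handles along }\Lambda_+,\ \Lambda_-,\ \Lambda_w).\]
Thus $V_w$ is obtained from the subcritical part $V_0$ of $E$ by attaching handles along $\Lambda_w$ and along a link $L$. Neither $V_0$ nor $L$ depends on $w$.

\subsection{Proof of the computability results}

We need four propositions.

\begin{proposition}\label{prop:loose}
If $w\in H$, then $\Lambda_w$ is loose in $\partial V_0\setminus L$.
\end{proposition}

\begin{proposition}\label{prop:nonzero}
If $w\notin H$, then the cocore of the handle along $\Lambda_w$ is non-zero in $\W(V_w)$.
\end{proposition}

\begin{proposition}\label{prop:merge}
There are a subcritical domain $V$, consisting of a $0$-handle and an $(n-1)$-handle, and explicit Legendrian spheres $\Lambda'_w\subset\partial V$, all missing a fixed open set, with the following properties. Let $X_w$ be $V$ with a handle attached along $\Lambda_w'$.
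\begin{enumerate}
\item $X_w$ is diffeomorphic to a ball.
\item If $w\in H$, then $\Lambda'_w$ is loose.
\item If $w\notin H$, then the cocore of $X_w$ is non-zero.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:plumb}
Let $W$ be a connected Weinstein domain of dimension $2n$ with $SH^*(W)\neq0$. There are explicit Weinstein domains $W_w$, each obtained from $W$ by attaching a smoothly trivial cobordism, such that:
\begin{enumerate}
\item if $w\in H$, then the cobordism is flexible;
\item if $w\notin H$, then the only idempotents of $SH^*(W_w)$ are $0$ and $1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:symp} and \ref{thm:cont}]
Let $w=w_P$ and $X_P=X_w$. If $G_P$ is trivial, then $X_P$ is a flexible ball. By (F2) it is deformation equivalent to the standard ball, so its completion and boundary are standard. Otherwise $SH^*(X_P)\neq0$. Then $\widehat X_P$ is not symplectomorphic to $\C^n$ by (W5), and $\partial X_P$ is not standard by (W6). In both cases the almost contact structure is standard, since it extends over the ball.
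\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sympgen}]
Let $w=w_P$. Suppose first that $SH^*(W)$ has finitely many idempotents. Let $W_P$ be the boundary connected sum $W\natural X_P$. If $G_P$ is trivial, this is deformation equivalent to $W$. Otherwise $SH^*(W_P)=SH^*(W)\times SH^*(X_P)$ has strictly more idempotents than $SH^*(W)$.

If $SH^*(W)$ has infinitely many idempotents, let $W_P=W_w$. If $G_P$ is trivial, this is deformation equivalent to $W$ by (F2). Otherwise $SH^*(W_P)$ has at most two idempotents. The choice between the two cases depends only on $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contgen}]
Let $W$ be the flexible filling, and let $\xi_P$ be the contact structure on $\partial(W\natural X_P)\cong Y$. It is standard on the second summand when $G_P$ is trivial. Otherwise it has a Weinstein filling with $SH^*\neq0$, and (W6) applies.
\end{proof}

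\begin{proof}[Proof of Theorem \ref{thm:leg}]
Attach a handle to $V$ along a fixed Legendrian sphere which generates $H_{n-1}(V)$ and has a loose chart in the open set missed by all the $\Lambda'_w$. The result is the standard ball by (F2). After a small perturbation, $\Lambda_w'$ lies in its boundary. If $w\in H$, it is still loose by Lemma \ref{lem:keep}. If $w\notin H$, attaching a handle along it gives a domain with a non-zero cocore. That domain is not flexible, so $\Lambda'_w$ is not loose.
\end{proof}

\section{Parallel transport and looseness}\label{sec:loose}

\begin{proof}[Proof of Proposition \ref{prop:loose}]
The Liouville flow identifies $\partial V_0\setminus L$ with the complement in $\partial(E\setminus N)$ of $\Lambda_\pm$ and the remaining belt spheres. We move $\Lambda_w$ in this complement.

\emph{Step 1.} Since $w\in H$, moving the ball $U'$ around a suitable loop in $B\setminus U$ gives a path of placements from $\kappa_w$ to $\kappa_1$. So $\Lambda_w$ is isotopic to $\Lambda_1=\Lambda$ over $B\setminus U$. All the belt spheres and both $\Lambda_\pm$ lie over $U$, so this isotopy misses them.

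\emph{Step 2.} The slice of $\Omega$ at $u=0$ is a ball in $D$ with a groove, and $b$ lies outside it. Choose a path outside this ball from $b$ to a point in the groove very close to the cusp edge. Choose a compactly supported isotopy $\psi_s$ of $D$ such that $\psi_s^{-1}(b)$ follows this path and $\psi_1$ is a translation near its end. Move $\Lambda$ by the lift of $\mathrm{id}_c\times\psi_s$.

The front never contains $(0,b)$, so the Legendrian misses $\partial N$. Over $-2\leq u\leq4$ it always has $p_u=0$. On the other hand, $\Pi$ and $\Lambda_\pm$ lie over $-1\leq u\leq\frac72$ and have $p_u\neq0$. So it misses these too, and hence it also misses the other belt spheres.

\emph{Step 3.} There is now a small ball $O$ around $(0,b)$, disjoint from the fronts of $\Pi$ and $\Lambda_\pm$, in which our front is a cuspidal edge with $(0,b)$ between its two sheets. Lemma \ref{lem:chart} in the appendix gives a loose chart in the part of $\partial(E\setminus N)$ which comes from $O$. This chart misses $\Lambda_\pm$ and the remaining belt spheres.
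\end{proof}

\section{Modules from curves}\label{sec:modules}

In this section we prove Proposition \ref{prop:nonzero}. We first work with trivial bundles, and then glue.

\subsection{The sheaf of a curve}

Let $Q$ be a closed connected manifold. We also write $\Pi$ for the conormal of $\{u=1,2\}$ in $S^*(c\times Q)$. Consider a Legendrian stop $\Lambda^0\subset S^*(c\times Q)\setminus\Pi$, and cut $\widehat S\times T^*Q$ along the four arcs times $T^*Q$. By (W3) and (W4), a module over $\W(\widehat S\times T^*Q,\Lambda^0)$ consists of three things: a sheaf on $c\times Q$ with microsupport at infinity in $\Pi\cup\Lambda^0$, a module on $S'\times T^*Q$, and an isomorphism between their restrictions to the cut. We draw three conclusions.

\begin{enumerate}
\item[(a)] A sheaf whose microstalks along $\Pi$ vanish extends by zero to a module.
\item[(b)] Morphisms between such a module and any other module are the same as morphisms between their sheaves.
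\item[(c)] If $\Lambda^0$ is empty, a module which vanishes on $S'\times T^*Q$ is a local system on $c\times Q$.
\end{enumerate}

Regard $D$ as a ball in $S^{n-1}$. For $g\in\Gamma$, let $\Y_g$ be the Yoneda module of the closed graded exact Lagrangian $g(c)\times S^{n-1}$ in $\widehat S\times T^*S^{n-1}$. Let $\F_g$ be its sheaf on $c\times S^{n-1}$. The curve $g(c)$ meets the fiber $T^*_0c$ transversally in one point, so $\F_g$ has rank one at $u=0$. We write $\K_A$ for the constant sheaf on a locally closed set $A$, extended by zero.

\begin{lemma}\label{lem:strand}
Let $g\neq1$. The restriction of $\F_g$ to $(-3,5)\times D$ has a shift of $\K_{J\times D}$ as a direct summand, where $J=(-3,i)$ or $J=(-3,i]$ for some $i\in\{1,2\}$.
\end{lemma}

\begin{proof}
Over $D$ the sheaf is pulled back from a sheaf on $c$ which is constructible with respect to the points $1$ and $2$. Its restriction to $(-3,5)$ is a complex of representations of a quiver of type $A$. So it is a direct sum of shifts of constant sheaves on intervals. Exactly one of these intervals contains $0$. Call it $J$. We must exclude $J=(-3,5)$.

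Suppose $J=(-3,5)$. The stalks outside $[1,2]$ have rank one, so the other summands are supported in $[1,2]$. The splitting therefore extends around the circle, and $\F_g|_{c\times D}$ has a rank one local system as a summand.

Pull $\Y_g$ back along the K\"unneth functor which multiplies Lagrangians in $S$ by $T^*_bS^{n-1}$. This gives the Yoneda module $\Y$ of the curve $g(c)$ in $\W(S)$. On $\W(S_c)$ this functor factors through $\W(T^*(c\times D),\Pi)$. So the restriction of $\Y$ to $S_c$ has a non-zero summand which vanishes on the four cutting arcs. By (W3) it extends by zero to a summand of $\Y$. But $\Y$ is indecomposable, since $HF^0(g(c),g(c))=\K$. Hence $\Y$ vanishes on $S'$.

Taking Euler characteristics, $g(c)$ has intersection number zero with every arc in $S'$. So $g[c]$ is a multiple of $[c]$, contradicting Lemma \ref{lem:action}.
\end{proof}

\subsection{Two local modifications}

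\begin{lemma}\label{lem:pass}
Let $g\neq1$. There is a module $\M_g$ over $\W(\widehat S\times T^*S^{n-1},\Lambda_+\cup\Lambda_-)$ which vanishes on $N$ and has rank at most one on the linking discs of $\Lambda_\pm$. Its restriction to $\widehat S\times T^*\partial U$ is isomorphic to that of $\Y_g$.
\end{lemma}

\begin{proof}
Consider the two half open saucers
\[Z_+=\{\varphi_-(x)\leq u<\varphi_+(x)\},\qquad Z_-=\{\varphi_-(x)<u\leq\varphi_+(x)\}.\]
The sheaf $\K_{Z_\pm}$ has microsupport $\Lambda_\pm$ at infinity, with rank one microstalk. Its support is a compact subset of $(-3,5)\times\operatorname{int}U$. By (a) it defines a module.

Let $J$ be as in Lemma \ref{lem:strand}, and recall that the cusp edge of the saucer lies at $u=3$.
\begin{itemize}
\item If $J=(-3,i)$, then $Z_+\cap(J\times D)$ is closed in $J\times D$ and open in $Z_+$. This gives a morphism $\K_{J\times D}\to\K_{Z_+}$.
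\item If $J=(-3,i]$, then $Z_-\cap(J\times D)$ is closed in $Z_-$ and open in $J\times D$. This gives a morphism $\K_{Z_-}\to\K_{J\times D}$.
\end{itemize}
In each case the morphism is an isomorphism on stalks at $(0,b)$. Since $\K_{Z_\pm}$ is compactly supported in $(-3,5)\times D$, we get a morphism between $\F_g$ and a shift of $\K_{Z_\pm}$ with the same property. By (b) it is a morphism of modules. Let $\M_g$ be its fiber in the first case and its cone in the second.

The value of $\M_g$ on $N$ is its stalk at $(0,b)$, which is zero. On the linking discs of $\Lambda_\pm$ only the saucer contributes. Finally, $\W(\widehat S\times T^*\partial U)$ is generated by products of a cotangent fiber with $T_0^*c$ or with arcs in $S'$. The saucer module vanishes on all of these, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:fill}
There is a module $\M_1$ over $\W(\widehat S\times T^*S^{n-1},\Lambda)$ which has rank one on the linking disc of $\Lambda$. Its restriction to $\widehat S\times T^*\partial U'$ is isomorphic to that of $\Y_1$.
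\end{lemma}

\begin{proof}
Let $A\subset c\times S^{n-1}$ be the complement of $\Omega$ together with the part of $\partial\Omega$ where $t>0$. Along the smooth part of $\partial\Omega$, the microsupport of $\K_A$ is the chosen conormal. Near the cusp edge, $A$ is a half open wedge, which is the standard model of a sheaf at a cusp. So $\K_A$ has microsupport $\Lambda$ at infinity, with rank one microstalk. Let $\M_1$ be its extension by zero.

Both $\M_1$ and $\Y_1$ vanish on $S'\times T^*S^{n-1}$, and both have rank one at the points of $\{0\}\times\partial U'$. By (c) with $Q=\partial U'$, their restrictions are rank one local systems. Over $\Z/2$ these are isomorphic, after shifting $\M_1$ if necessary.
\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
Use the Liouville form $\lambda_{\rm can}+\mu_{\kappa_w}$, and stop $\widehat E$ at $\Lambda_+\cup\Lambda_-\cup\Lambda_w$. Cut it along the hypersurfaces lying over $\partial U$, $\partial U'$ and the $\Sigma_i$. Up to deformation each piece is a subsector of $\widehat S\times T^*S^{n-1}$. Restrict the following modules to the three pieces:
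\[
\begin{array}{ll}
\bigoplus_{h\in H}\M_{hw} & \text{over }U,\\[3pt]
\M_1\oplus\bigoplus_{h\in H\setminus\{1\}}\Y_{w^{-1}hw} & \text{over $U'$, in the trivialization }\kappa_w,\\[3pt]
\bigoplus_{h\in H}\Y_{hw} & \text{over the rest of $B$.}
\end{array}
\]
The first line makes sense because $w\notin H$, so that $hw\neq1$ for all $h\in H$.

These modules agree over $\partial U$ by Lemma \ref{lem:pass}. They agree over $\partial U'$ by Lemma \ref{lem:fill}, since $w\times\mathrm{id}$ takes $\Y_{w^{-1}hw}$ to $\Y_{hw}$. Now consider $\Sigma_i$. The identification between neighbourhoods of its two copies extends to a diffeomorphism of $S^{n-1}$, and the cotangent lift of this diffeomorphism preserves each Lagrangian $g(c)\times S^{n-1}$. So the gluing map takes the restriction of $\Y_{hw}$ to that of $\Y_{g_ihw}$. This only permutes the summands.

By (W3) we obtain a module on the stopped manifold. Its restrictions to $T^*\Lambda_\pm$ and $T^*\Lambda_w$ are sums of rank one modules, so it extends over the three handles. It vanishes on $N$, so it descends to $\W(V_w)$. It has rank one on the cocore of the handle along $\Lambda_w$, and so this cocore is non-zero.
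\end{proof}

\section{Merging handles}\label{sec:merge}

\begin{proof}[Proof of Proposition \ref{prop:merge}]
\emph{Step 1: making every cocore non-zero.} Attach a trivial $(n-1)$-handle to $V_0$, giving $V_1$. Let $\Lambda_*$ be the Legendrian sphere which cancels this handle. Let $L_w\subset\partial V_1$ consist of $\Lambda_w$, two parallel copies of each component of $L$, and three parallel copies of $\Lambda_*$. Parallel copies are small Reeb push-offs. Let $V_w^+$ be $V_1$ with handles attached along $L_w$.

Suppose $w\notin H$. Deleting the extra copies turns $V_w^+$ into $V_w$, so the cocore belonging to $\Lambda_w$ is non-zero in $\W(V_w^+)$ by Proposition \ref{prop:nonzero}. The cores of two adjacent parallel handles fit together with the Reeb cylinder between them to give a Lagrangian sphere. This sphere meets each of the two cocores once. Hence all the other cocores are non-zero too.

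Let $\mathbf K$ be a graded vector space of countably infinite dimension in every degree. Take the sum of the Yoneda modules of all the cocores and tensor it with $\mathbf K$. This gives a module $\M$ over $\W(V_w^+)$ whose value on every cocore is isomorphic to $\mathbf K$.

\emph{Step 2: merging.} Merge $L_w$. This gives a domain $X'_w$, obtained from a fixed subcritical domain $V_2$ by attaching one handle along a sphere $\Lambda'_w$. Here $V_2$ is $V_1$ with some $1$-handles attached.

If $w\in H$, then $\Lambda_w'$ is loose in $\partial V_2$ by Proposition \ref{prop:loose}. If $w\notin H$, restrict $\M$ to $V_1$ stopped at $L_w$. On each component of $L_w$ it is the constant local system with fiber $\mathbf K$, because it extends over the handle. So by (W3) it glues to the constant local system $\mathbf K$ on $T^*Z$. Any shift of $\mathbf K$ is isomorphic to $\mathbf K$, so the gradings cause no difficulty. Thus the cocore of $X_w'$ is non-zero.

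We orient $L_w$ so that the two copies of each component of $L$ have opposite orientations, and so that the three copies of $\Lambda_*$ have signs $+,+,-$. The sphere $\Lambda_w$ is null-homologous, as it lies over a ball in $B$ and $H_{n-1}(S)=0$. Hence $[\Lambda_w']=[\Lambda_*]$ in $H_{n-1}(V_2)$. This class is primitive and does not depend on $w$.

\emph{Step 3: killing the topology.} The tangent bundle of $V_2$ is trivial. So by the h-principle for isotropic embeddings \cite[Chapter 7]{CE}, we can attach subcritical handles, extending the trivialization, until the domain is $(n-2)$-connected. It is then homotopy equivalent to a wedge of $(n-1)$-spheres, and $[\Lambda_*]$ is still primitive.

Complete $[\Lambda_*]$ to a basis of $H_{n-1}$. Represent the other basis elements by a loose Legendrian link, and attach handles along it. The spheres $\Lambda_w'$ vary only over $B\setminus U$, so they all miss some fixed open set. We put the loose charts in one part of this set and keep another part free. For dimension reasons, a small perturbation makes $\Lambda'_w$ disjoint from all the attaching spheres used in this step.

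Call the resulting domain $V$. It is flexible and simply connected, and it has the homology of $S^{n-1}$, generated by $[\Lambda'_w]$. By Smale's handle theory and (F2), it can be deformed to have just a $0$-handle and an $(n-1)$-handle. The domain $X_w$ is contractible with simply connected boundary, so it is diffeomorphic to a ball. This is (1). Assertion (2) follows from Step 2 and Lemma \ref{lem:keep}. Assertion (3) follows from Step 2, because $X_w$ is obtained from $X_w'$ by attaching further handles.

\emph{Step 4: explicitness.} Everything except $\Lambda_w$ is chosen once and for all. This is a finite amount of data, which we may take to be computable. The sphere $\Lambda_w$ is obtained from $\Lambda$ by applying the Dehn twists spelled out by $w$ and then integrating Gray's vector field, which is given by an explicit formula. Both operations are supported over $K$, so all the $\Lambda_w$ share a fixed disc. We put the foot of the $1$-handle on this disc. The perturbation in Step 3 can be found by search, since disjointness is a generic condition which can be verified from a finite approximation. So $\Lambda'_w$ can be computed from $w$.
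\end{proof}

\section{Plumbing}\label{sec:plumb}

We use one more known computation \cite{KL}. The plumbing of two copies of $T^*D^n$ at a point is a sector whose symplectic boundary is two copies of $T^*S^{n-1}$. For $n\geq3$ its category is freely generated by two closed morphisms $x,y$, in opposite directions, between the two cotangent fibers. The two boundary inclusions send the generator $t$ of $\W(T^*S^{n-1})=\K[t]$ to $xy$ and $yx$. In this section we ignore gradings.

\begin{proof}[Proof of Proposition \ref{prop:plumb}]
Let $W^\circ$ be the subcritical part of $W$, stopped at the attaching spheres of the critical handles. Its linking discs correspond to the cocores of $W$. Let $C_1,\dots,C_m$ be those which are non-zero in $\W(W^\circ)$. We have $m\geq1$ because $SH^*(W)\neq0$.

\emph{Step 1: the domain.} Take four parallel copies of each $C_i$. Merge their boundary spheres in $\partial W$ with $\Lambda'_w\subset\partial V$. This uses $4m$ handles of index one. One of them joins $V$ to $W$, and we cancel the others topologically with $2$-handles. Call the result $W_w$.

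The boundary of each $C_i$ is null-homotopic in $W$. So $W_w$ has the simple homotopy type of $W\vee X_w$ relative to $W$. The handles of the cobordism $W_w\setminus W$ have index at most $n$, so both of its ends have the fundamental group of $W$. By the s-cobordism theorem it is a product. If $w\in H$, then its only critical handle is attached along a loose sphere. This proves (1).

\emph{Step 2: its category.} From now on let $w\notin H$. The $2$-handles do not affect $\W$. Without them, $W_w$ is the plumbing of $W$ and $X_w$ at $4m$ points, where the core of the critical handle of $X_w$ crosses the core dual to each $C_i$ four times.

Let $C_0$ be the linking disc of $\Lambda_w'$ in $\W(V,\Lambda'_w)$. It is non-zero by Proposition \ref{prop:merge}. Let $\A$ be a dg model for the full subcategory of $\W(V,\Lambda'_w)\sqcup\W(W^\circ)$ on the objects $C_0,\dots,C_m$. Let $t_i$ be the endomorphism of $C_i$ coming from the corresponding attaching sphere.

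The category of the cotangent bundle of a disc with holes is freely generated by the classes $t$ of the holes, and the class of the outer boundary is their sum. So by (W3), $\W(W_w)$ is generated by the dg category $R$ obtained from $\A$ by freely adjoining the following. There are closed morphisms
\[x_{ij}:C_0\to C_i,\qquad y_{ij}:C_i\to C_0\qquad(1\leq i\leq m,\ 1\leq j\leq4),\]
and endomorphisms $e_i$ of $C_i$ for $0\leq i\leq m$, with
\[de_0=t_0+\sum_{i,j}y_{ij}x_{ij},\qquad de_i=t_i+\sum_jx_{ij}y_{ij}\quad(i\geq1).\]

\emph{Step 3: a basis for $H^*(R)$.} Order the letters $x_{ij},y_{ij}$ so that $y_{12}$ is the largest $y$ and, for each $i$, $x_{i1}$ is the largest $x_{ij}$. Order words first by length and then lexicographically. The leading monomials of $de_0$ and $de_i$ are $y_{12}x_{12}$ and $x_{i1}y_{i1}$. No two of these can overlap in a word.

Filter $R$ by assigning to each product the word obtained by deleting its factors from $\A$ and replacing each $e_i$ by the leading monomial of $de_i$. This filtration is exhaustive and bounded below. The associated graded category is the free product of $\A$ with the free category on the $x,y,e$ in which each $de_i$ is replaced by its leading monomial.

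Since the leading monomials do not overlap, the second factor is a sum of tensor products of acyclic two term complexes, together with the words in $x,y$ containing no leading monomial. Call these words \emph{reduced}. Choose a basis of $H^*(\A)$ containing the identity morphisms, which are non-zero. The cohomology of the associated graded category then has the following basis: the identities, and the alternating products of non-identity basis elements of $H^*(\A)$ with non-empty reduced words. Each such product is represented by a cycle in $R$. So these products form a basis of $H^*(R)$.

\emph{Step 4: the center.} Let $(z_0,\dots,z_m)$ be a central element of $H^*(R)$. Then
\[z_ix_{ij}=x_{ij}z_0\qquad(i\geq1,\ j=3,4).\]
The letters $x_{i3},x_{i4}$ occur in no leading monomial, so multiplying by one of them on either side sends distinct basis elements to distinct basis elements. Hence every non-identity basis element occurring in $z_i$ begins with $x_{i3}$, and it also begins with $x_{i4}$. This is impossible, so $z_i$ is a scalar. The same equation then shows that $z_0$ is the same scalar.

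By (W5), an idempotent $\epsilon$ of $SH^*(W_w)$ is an idempotent endomorphism of the diagonal bimodule of $R$. It induces a central element of $H^*(R)$, which is therefore $0$ or $1$. So the summand of the diagonal bimodule cut out by $\epsilon$ or by $1-\epsilon$ is acyclic, and $\epsilon$ is $0$ or $1$. This proves (2).
\end{proof}

\section{Appendix: A loose chart}

The following lemma is closely related to the loose handle slides of \cite{L1}. We give a direct proof.

\begin{lemma}\label{lem:chart}
Let $O\subset\R^n$ be a ball around $0$. Suppose that $S^*O$ is an open subset of the boundary of a Weinstein domain $E$, and that $S^*_0O$ is the boundary of a cocore $N$. Let $\Lambda$ be a Legendrian whose front in $O$ is a cuspidal edge with $0$ between its two sheets. Then $\Lambda$ is loose in $\partial(E\setminus N)$. The loose chart can be found in the union of $S^*(O\setminus0)$ and the attaching sphere of the deleted handle.
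\end{lemma}

\begin{proof}
\emph{The model.} Up to isotopy, the effect of deleting the handle depends only on the germ of the contact structure along the belt sphere. So we may use the model $\R^{2n}$ with Liouville form $2p\cdot dq+q\cdot dp$ and Liouville field $2p\,\partial_p-q\,\partial_q$. Write $q^\perp$ for the component of $q$ orthogonal to $p$. The map
\[(q_0,p)\mapsto(q,p),\qquad q=(p\cdot q_0)\,p+2q_0^\perp,\]
is a contactomorphism from $S^*\R^n$ to the hypersurface $\{|p|=1\}$ of the model. Away from $q=0$, the Liouville flow carries this hypersurface into $\{|q|=1\}$, which is the new boundary. The latter is $J^1(S^{n-1})$, and the front coordinates of the image of $(q,p)$ are
\[\theta=q/|q|,\qquad z=(p\cdot q)\,|q|.\]
These maps commute with $O(n)$. They take dilations of $q_0$ to rescalings of the fibers of $J^1(S^{n-1})$.

\emph{A planar computation.} Take $n=2$ and identify $\R^2$ with $\C$. Consider the cusp of the astroid
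\[q_0=\sin^3\phi+i\cos^3\phi,\qquad p=e^{i\phi},\qquad|\phi|<\pi/4.\]
With $h=\frac12\sin2\phi$ we have $q_0=(h+ih')e^{i\phi}$, and so $q=(h+2ih')e^{i\phi}$. Put $\vartheta=\arg q-\pi/2$. Then
\[\vartheta=\phi-\arctan\big(\tfrac14\tan2\phi\big),\qquad z=h|q|,\qquad\frac{dz}{d\vartheta}=2h'|q|,\]
where $|q|^2=\frac14+\frac{15}4\cos^22\phi$.

The function $\vartheta$ is odd, and its derivative has the sign of $8\cos^22\phi-7\sin^22\phi$. So for $\phi>0$ it rises to a maximum smaller than $0.15$ and then falls to $-\pi/4$. The new front therefore has exactly two cusps. The coordinate $z$ has the sign of $\phi$, so the halves $\phi>0$ and $\phi<0$ do not meet. The slope is strictly decreasing in $|\phi|$, so the two branches of each half meet only at their cusp. Thus over $I=\{|\vartheta|<\frac15\}$ the front is a properly embedded zigzag.

\emph{General $n$.} Write $\R^n=\R_t\times\R^{n-1}_y$, and rotate the astroid about the $t$ axis, so that $t=\sin^3\phi$ and $|y|=\cos^3\phi$. By equivariance, the image of its Legendrian lift over $I\times S^{n-2}$ has front $(\text{zigzag})\times S^{n-2}$. Let $O'\subset S^{n-2}$ be a small neighbourhood of a unit vector $v$. By (F1), a compact part of $J^1(I\times O')$ contains a loose chart.

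The angle between $q_0$ and $q$ is always at most $\arctan(1/\sqrt8)<0.35$. So, apart from points of the attaching sphere, this chart comes from covectors lying over the truncated cone
\[T=\{q_0:\ \angle(q_0,v)<\pi/4,\ 0<|q_0|\leq R\}\]
for some constant $R$. Hence any Legendrian whose front agrees with the rotated astroid inside $T$ is loose. The same holds after dilating $T$ and the astroid by any $\delta>0$.

Finally, in suitable coordinates the front of $\Lambda$ consists of two graphs $t=\pm f(y)$ over a half space $\Delta$ with $0$ in its interior. Compactly supported deformations of $\Delta$ and $f$ give Legendrian isotopies. These miss $S_0^*O$ as long as $0$ stays in the interior of $\Delta$, where $f>0$. Take $\delta$ small and let $v$ point from $0$ towards $\partial\Delta$. In a sector around $v$, out to radius $R\delta$, deform $\Delta$ to the ball of radius $\delta$. In this sector deform $f$ to the profile of the dilated astroid, except near $y=0$, where we keep $f$ smooth and larger than $|y|$. The front then agrees with the dilated astroid inside $\delta T$, as required.
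\end{proof}

\end{document}
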